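\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\newcommand{\psd}{\rank_{\mathrm{psd}}}
\newcommand{\R}{\mathbb{R}}

\title{On the Semidefinite and Nonnegative Ranks of Polygons and Three-Dimensional Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nonnegative rank and the semidefinite rank of the slack matrix of a polytope are the sizes of its smallest linear and semidefinite extended formulations. Counting arguments show that some polygons with $n$ vertices need size of order $n^{1/2}$ in the first case and $n^{1/4}$ in the second, while the best published upper bound for both is $O(n^{2/3})$. In this paper, we introduce a hierarchical structure on nonnegative matrices, called a tower, and turn it into exact factorizations. We deduce that every polygon with $n$ vertices has a semidefinite extended formulation of size $n^{1/4+o(1)}$. This determines the worst-case exponent for the semidefinite rank of rank-three matrices, and shows that semidefinite formulations are almost quadratically smaller than linear ones for almost all polygons. We also prove that three-dimensional polytopes with $n$ vertices and polynomially bounded integer coordinates have linear formulations of size $n^{1/2+o(1)}$ and semidefinite formulations of size $n^{1/4+o(1)}$. Both exponents are optimal.
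\end{abstract}

\section{Introduction}\label{intro}

Let $M$ be a nonnegative matrix. Its nonnegative rank $\rank_+(M)$ is the least $k$ for which $M(x,y)=\langle A_x,B_y\rangle$ with vectors $A_x,B_y\in\R^k_+$. Its semidefinite rank $\psd(M)$ is defined in the same way with real positive semidefinite $k$-by-$k$ matrices $A_x,B_y$. Diagonal matrices show that
\[
\psd(M)\le\rank_+(M).
\]
Both quantities have a geometric meaning. A linear extended formulation of size $k$ represents a polytope as the projection of a polyhedron with $k$ facets. A semidefinite one represents it as the projection of the solution set of a $k$-by-$k$ linear matrix inequality. The smallest sizes are the nonnegative rank \cite{Y91} and the semidefinite rank \cite{FMPTW,GPT} of the slack matrix, whose ordinary rank is the dimension of the polytope plus one.

How small must these ranks be when the ordinary rank is small? Gillis and Glineur \cite{GG} studied the nonnegative rank through nested polytopes, and asked whether an $n$-by-$n$ matrix of rank three can have nonnegative rank $n$ for every $n$. It cannot: Shitov \cite{S2} proved the bound $O(n^{2/3})$. To our knowledge, nothing better has been published for the semidefinite rank, where the best lower bound is $\Omega(n^{1/4})$ \cite{GRT}. For rank four, sublinear bounds have been published for random polytopes \cite{KSZ}, but not for general matrices, even with small integer entries. We review these results in Section~\ref{upper}.

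The purpose of this paper is to show that the known lower bounds give the right exponents. For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that the following holds for all nonnegative matrices $M$ with $n$ columns.
\begin{itemize}
\item If $\rank(M)\le3$, then (Theorem~\ref{rank3})
\[
\psd(M)\le C_\varepsilon\, n^{1/4+\varepsilon}.
\]
\item If $\rank(M)\le4$ and the nonzero entries lie in $[1,\kappa]$, then (Theorem~\ref{rank4})
\[
\rank_+(M)\le C_\varepsilon\,\kappa^\varepsilon n^{1/2+\varepsilon}
\quad\text{and}\quad
\psd(M)\le C_\varepsilon\,\kappa^\varepsilon n^{1/4+\varepsilon}.
\]
\end{itemize}
In Section~\ref{towers}, we define towers and construct factorizations from them. In Section~\ref{upper}, we use the geometry of the plane and of three-dimensional space to cut a matrix into few pieces that have towers. In Section~\ref{appl}, we apply the bounds to slack matrices, to the approximation of convex bodies, and to Euclidean distance matrices.

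\medskip
\noindent\textbf{Notation.} A matrix is a function on $X\times Y$, where $X$ is the set of rows and $Y$ the set of columns. A \emph{rectangle} is a set $X'\times Y'\subseteq X\times Y$. For $u:X\to\R$ and $v:Y\to\R$, we write $uv$ for the matrix $u(x)v(y)$. Products of matrices on $X\times Y$ are entrywise, $J$ is the all-ones matrix, and $[\,\cdot\,]$ is the indicator of a condition. Logarithms are in base two.

Both ranks are subadditive and invariant under transposition. They do not increase when the rows are replaced by nonnegative combinations of rows. In particular, we may partition a matrix into rectangles and add up their ranks. For each of the two ranks, the matrices of a given format with rank at most $k$ form a closed set \cite{BCR,FGPRT}.

\section{Towers}\label{towers}

A \emph{system of blocks} is a family of nonempty rectangles with pairwise disjoint row sets and pairwise disjoint column sets. A tower is a nested sequence of such systems. After rescaling, the matrix is small inside the blocks, and it is large and easy to factorize between them.

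\begin{definition}
A \emph{tower} of depth $T$, width $b$ and distortion $K\ge1$ for a nonnegative matrix $M$ consists of one system of blocks for each level $l=0,\dots,T$, and of weights $u_l:X\to\R_+$, $v_l:Y\to\R_+$ for $1\le l\le T$. The only block of level $0$ is $X\times Y$. Each block of level $l\ge1$ is contained in a block of level $l-1$, of which it is a \emph{child}. The weights $u_l,v_l$ are positive exactly on the rows and columns of the blocks of level $l$. We require the following for $1\le l\le T$.
\begin{enumerate}
\item[(T1)] $M\le Ku_lv_l$ on the blocks of level $l$, and $M=0$ on those of level $T$.
\item[(T2)] In each block of level $l-1$, the rows are partitioned into at most $b$ classes, and so are the columns. The row set and the column set of each child are unions of classes. Call a product of two classes a \emph{tile}. On every tile not contained in a child, $M-u_lv_l$ is nonnegative and has nonnegative rank at most $11$.
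\end{enumerate}
\end{definition}

In particular, a block has at most $b$ children.

\subsection{Some Properties of Low-Rank Matrices}

\begin{lemma}\label{basis}
Let $E$ be a matrix of rank at most $\rho$ with entries in $[-1,1]$.
\begin{enumerate}
\item[(a)] $E=\sum_{i=1}^\rho f_ig_i$, where all $f_i,g_i$ take values in $[-1,1]$.
\item[(b)] $\rank_+(\rho J+E)\le2\rho$.
\item[(c)] If $\rho=4$ and $0<\delta\le1$, the rows and columns can be given labels from a fixed set of size at most $(17/\delta)^4$ so that each entry is within $\delta$ of a number determined by its two labels. This number does not depend on $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Among the columns, choose a basis of the column space with maximum volume. By Cramer's rule, every column has coordinates in $[-1,1]$ in this basis, which gives (a). Part (b) follows from
\begin{equation}\label{pm}
2(J+fg)=(1+f)(1+g)+(1-f)(1-g).
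\end{equation}
For (c), round the vectors $(f_i(x))_i$ and $(g_i(y))_i$ towards zero to multiples of $\delta/8$. Use the rounded vectors as labels and their inner product as the number.
\end{proof}

Let $M$ be nonnegative, of rank at most four, and without zero columns. Choose a maximum-volume basis among its rows, and let $\nu(y)$ be the sum of these rows in column $y$. Then
\begin{equation}\label{nu}
\max_xM(x,y)\le\nu(y)\le4\max_xM(x,y).
\end{equation}
After dividing each column $y$ by $\nu(y)$, the entries lie in $[0,1]$ and the columns lie in an affine space of dimension at most three. We can then view the columns as points of $\R^3$ and the rows as affine functions. We call such a matrix \emph{normalized}.

The next lemma is a version of Dudley's packing argument \cite{D74}.

\begin{lemma}\label{packing}
There is a constant $C_0\ge1$ with the following property. Let $0<\theta\le1$. If an $N$-by-$N$ matrix of rank at most four has entries in $[0,1]$, diagonal entries at most $\theta$, and off-diagonal entries at least $2\theta$, then $N\le C_0/\theta$.
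\end{lemma}
\begin{proof}
Assume $N\ge2$, so that $2\theta\le\nu\le4$. For $\nu_0=2\theta(3/2)^m$, consider the normalized columns $y_i$ with $\nu_0\le\nu<3\nu_0/2$. Row $i$ is smaller at $y_i$ than at every other $y_j$ by at least $\gamma=\theta/(3\nu_0)$.

By John's theorem, we may assume that $Q=\conv\{y_i\}$ lies between concentric balls of radii $1$ and $3$ in its affine hull. The rows then have gradients of norm at most one. Hence there are unit vectors $e_i$ with $\langle e_i,y_i-y_j\rangle\ge\gamma$ for $j\ne i$. The points $z_i=y_i+e_i$ lie on the boundary of the sum of $Q$ and the unit ball of $\R^3$, and
\[
\|z_i-z_j\|^2\ge4\langle e_i-e_j,y_i-y_j\rangle\ge8\gamma .
\]
This boundary is the image of a sphere of radius $4$ under the nearest-point map, which is $1$-Lipschitz. So there are $O(1/\gamma)=O(\nu_0/\theta)$ such columns. Summing over $m$ gives the result.
\end{proof}

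\subsection{Regular Towers}

Set $u_0=\max M$ and $v_0=1$. Let $b_l$ be the largest number of children of a block of level $l-1$, with $b_l=1$ if there are none. For $\Lambda\ge8$, a \emph{$\Lambda$-regular tower} consists of blocks, classes and weights as above, with the conditions on $M$ replaced by the following ones.
\begin{enumerate}
\item[(R1)] $M\le u_lv_l$ on the blocks of level $l$, and $M=0$ on those of level $T$.
\item[(R2)] For $0\le\lambda\le\Lambda$, the matrix $M-\lambda u_lv_l$ is nonnegative and has nonnegative rank at most $12$ on every tile of a block of level $l-1$ that is not contained in a child.
\item[(R3)] $u_l\le(C_0/b_l)\,u_{l-1}$ and $v_l\le v_{l-1}$.
\item[(R4)] $b_1\cdots b_T\le2^Tn$.
\end{enumerate}
Here $n$ is a given upper bound on the number of columns.

\begin{lemma}\label{regular}
Suppose that $M$ has rank at most four, $n$ columns, and a tower of depth $T$, width $b$ and distortion $K$. Then it can be partitioned into $O_{T,\Lambda}\big((K\log(2bn))^{8T}\big)$ rectangles, each with a $\Lambda$-regular tower of depth $T$ and width $b$.
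\end{lemma}
\begin{proof}
Whenever we pass to a rectangle, we delete the blocks that become empty and set their remaining weights to zero. On a tile, this either leaves $u_lv_l$ unchanged or makes it zero. Thus (R1)--(R4), once obtained, are preserved.

\emph{Step 1.} Let $\delta=1/(6\Lambda)$. Apply Lemma~\ref{basis}(c), with accuracy $\delta/K$, to $M/(Ku_lv_l)$ on every block of every level $l\ge1$. Use one more label for rows and columns outside the blocks. Partition the rows and the columns according to their $T$ labels. On each resulting rectangle there are numbers $c_l$ such that $|M/(u_lv_l)-c_l|\le\delta$ on all blocks of level $l$.

If some $c_l$ exceeds $5\delta$, take the first such $l$. By Lemma~\ref{basis}(b) with $\rho=5$, each block of level $l$ has nonnegative rank at most $11$. We delete all blocks of level $l$ or higher. At the remaining levels, $M\le6\delta u_lv_l=u_lv_l/\Lambda$ on the blocks. Dividing $u_l$ by $\Lambda$ gives (R1) and (R2).

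\emph{Step 2.} We obtain (R3) for $l=1,\dots,T$ in turn. Fix a block of level $l-1$. For each child $\sigma$, let $U_\sigma$ be the maximum of $u_l/u_{l-1}$ on its rows, and $V_\sigma$ the maximum of $v_l/v_{l-1}$ on its columns. By (R1) and (R2), $\Lambda U_\sigma V_{\sigma'}\le1$ for $\sigma\ne\sigma'$. Within the fixed block, multiply $u_l$ and divide $v_l$ by the same constant so that $\max_\sigma U_\sigma=1$. Call one maximizer \emph{exceptional}. All other children satisfy $U_\sigma,V_\sigma\le1$.

Give each of these other children a type $(U,V)$ with $U_\sigma\le U$ and $V_\sigma\le V$. The type is $(1/b,1)$ if $U_\sigma\le1/b$, and otherwise $(1,1/b)$ if $V_\sigma\le1/b$. In the remaining case, round $U_\sigma$ and $V_\sigma$ up to powers of two.

A block has at most $C_0/(UV)$ children of type $(U,V)$. This is clear for the first two types. For a rounded type, take from each child a row and a column attaining $U_\sigma$ and $V_\sigma$. The corresponding submatrix of $M/(u_{l-1}v_{l-1})$ has diagonal entries at most $UV$ and off-diagonal entries at least $\Lambda UV/4\ge2UV$, so Lemma~\ref{packing} applies.

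Partition the columns according to whether their block of level $l$ has a given type, is exceptional, or does not exist. There are $O(\log^2(2b))$ parts. For type $(U,V)$, replacing $(u_l,v_l)$ by $(Vu_l,v_l/V)$ gives (R3). In the exceptional part, each block of level $l-1$ has at most one child, and we give this child the weights $u_{l-1},v_{l-1}$. Then (R1) and (R3) hold, and so does (R2) because $u_lv_l=0$ on the tiles concerned. In the last part, $u_l$ and $v_l$ vanish.

\emph{Step 3.} For a column $y$, let $e_l(y)$ be the integer part of the logarithm of the number of columns in its block of level $l$, if there is one. Partition the columns according to the sequence $(e_l(y))_l$. In each part, $b_l\le2^{e_{l-1}-e_l+1}$ at all levels that have blocks. This gives (R4).
\end{proof}

\subsection{From a Tower to a Factorization}

The idea is to factorize all blocks of a level at once, with the same factors. This creates errors between different blocks. We will write these errors as differences of two entries of a table, and absorb them into the margin provided by (R2).

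Fix a regular tower. Number the children of each block of level $l-1$ with digits from $\{1,\dots,b_l\}$. Let $x_l$ be the digit of the block of level $l$ that contains row $x$, with $x_l=1$ if there is none, and define $y_l$ likewise. A block of level $j$ is determined by its \emph{address} $(x_1,\dots,x_j)$. Put
\[
k=\big\lceil(2^Tbn)^{1/4}\big\rceil
\qquad\text{and}\qquad
W_l=u_lv_l\,[x_l\ne y_l].
\]
We say that a matrix has \emph{cost} $c$ if it is nonnegative, its nonnegative rank is at most $ck^2$, and its semidefinite rank is at most $ck$. Costs add under sums, and a matrix of nonnegative rank at most $c$ has cost $c$.

The next lemma is the source of the two exponents. Splitting an address in two is a classical device of circuit synthesis \cite{L58}, and Hrube\v{s} \cite{H20} relates circuits to nonnegative factorizations of perturbed Hamming distance matrices. Square-root savings for the semidefinite rank appear in \cite{LWW}.

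\begin{lemma}\label{lookup}
Let $j\le T$, let $G$ be any function from $\prod_{i\le j}\{1,\dots,b_i\}$ to $[-1,1]$, and put $\beta_i=b_{i+1}\cdots b_j$. Then
\[
G(x_1,\dots,x_j)-G(y_1,\dots,y_j)+2\sum_{i\le j}\beta_i\,[x_i\ne y_i]
\]
has cost $2Tb$.
\end{lemma}
\begin{proof}
This matrix is the sum over $i\le j$ of $N_i=\Delta_i+2\beta_i[x_i\ne y_i]$, where
\[
\Delta_i=G(y_1,\dots,y_{i-1},x_i,\dots,x_j)-G(y_1,\dots,y_i,x_{i+1},\dots,x_j).
\]
We have $|\Delta_i|\le2$, and $\Delta_i=0$ if $x_i=y_i$. Hence $N_i\ge0$. Moreover, $N_i$ has at most $b_i\beta_i$ distinct rows and at most $b_1\cdots b_i$ distinct columns. By (R4), the product of these two numbers is at most $k^4$. One of them is therefore at most $k^2$, and $\rank_+(N_i)\le k^2$.

If $\beta_i\le k$, counting rows gives $\psd(N_i)\le bk$. Suppose that $\beta_i>k$. The support of $N_i$ splits into at most $b$ rectangles, one for each value of $x_i$, on which $N_i=2\beta_i+\Delta_i$. Consider one of them. After transposing if necessary, we can index its distinct columns by pairs $(p,q)\in\{1,\dots,k\}^2$. A row of $\Delta_i$, padded with zeros, becomes a $k$-by-$k$ matrix $H$ of spectral norm at most $2k$. Then
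\[
2\beta_i+H_{pq}=\left\langle
\begin{pmatrix}\beta_iI&H/2\\H^{\top}/2&\beta_iI\end{pmatrix},
\begin{pmatrix}e_p\\e_q\end{pmatrix}\begin{pmatrix}e_p\\e_q\end{pmatrix}^{\!\top}
\right\rangle ,
\]
where $e_p$ is the $p$th unit vector. Both matrices are positive semidefinite, so $\psd(N_i)\le2bk$.
\end{proof}

Call a matrix $fg$ \emph{$j$-bounded} if $|f|\le u_j$ and $|g|\le v_j$.

\begin{lemma}\label{absorb}
On some rectangle, let $R$ be a sum of $\rho$ matrices that are $j$-bounded, and suppose that $R$ vanishes on the blocks of level $j$. Then, on this rectangle, $R+2\rho^2C_0^T\sum_{1\le i\le j}W_i$ has cost $10\rho^2Tb$.
\end{lemma}
\begin{proof}
For $j=0$ we have $R=0$. Otherwise write $R(x,y)=u_j(x)v_j(y)\langle f(x),g(y)\rangle$ with $f(x),g(y)\in[-1,1]^\rho$. To the address of a block of level $j$, assign the orthogonal projector onto the span of the vectors $f(x)$, where $x$ runs over the rows of the rectangle in that block. Assign zero to unused addresses. Let $\Pi^x$ and $\Pi^y$ be the projectors at the addresses of $x$ and $y$.

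If $u_j(x)v_j(y)>0$, then $\Pi^xf(x)=f(x)$. Also $\Pi^yg(y)=0$, because $R$ vanishes on the blocks. Hence
\[
R=u_jv_j\sum_{p,q=1}^\rho f_pg_q\,\Delta_{pq},
\qquad\text{where }\Delta_{pq}(x,y)=\Pi^x_{pq}-\Pi^y_{pq}.
\]
Let $Q=2\sum_{i\le j}\beta_i[x_i\ne y_i]$. The entries of a projector lie in $[-1,1]$, so Lemma~\ref{lookup} applies to $Q\pm\Delta_{pq}$. By \eqref{pm}, the matrix
\[
Q+f_pg_q\Delta_{pq}=\frac{J+f_pg_q}{2}(Q+\Delta_{pq})+\frac{J-f_pg_q}{2}(Q-\Delta_{pq})
\]
has cost $8Tb$. Thus $R+\rho^2u_jv_jQ$ has cost $8\rho^2Tb$.

It remains to add $2\rho^2(C_0^Tu_iv_i-\beta_iu_jv_j)[x_i\ne y_i]$ for each $i\le j$. By (R3), $\beta_iu_j\le C_0^Tu_i$ and $v_j\le v_i$. The identity $uv-u'v'=(u-u')v+u'(v-v')$ shows that each added matrix has nonnegative rank at most $2b$.
\end{proof}

\begin{theorem}\label{main}
Let $M$ be a nonnegative matrix of rank at most four with $n$ columns. If $M$ has a tower of depth $T$, width $b$ and distortion $K$, then
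\[
\rank_+(M)\le A\,n^{1/2}\quad\text{and}\quad\psd(M)\le A\,n^{1/4},
\]
where $A=O_T\big(b^6(K\log(2bn))^{8T}\big)$.
\end{theorem}
\begin{proof}
Let $C_1=2\cdot17^2C_0^{T+1}$. Define $\lambda_T,\dots,\lambda_1$ by
\[
\lambda_l=4+C_1\sum_{i>l}\lambda_i,
\]
and let $\Lambda=\max(8,\lambda_1)$. These numbers depend only on $T$. By Lemma~\ref{regular}, it suffices to prove that a matrix $M$ with a $\Lambda$-regular tower has cost $O_T(b^5)$.

By (R1) and Lemma~\ref{basis}(a), $M$ is a sum of four $l$-bounded matrices on each block of level $l$. The blocks share no rows or columns, so their factors combine into functions on $X$ and $Y$, which we extend by zero. We obtain a sum $M_l$ of four $l$-bounded matrices that agrees with $M$ on all blocks of level $l$. We have $M_0=M$, and we take $M_T=0$.

Fix $l\ge1$. Label each row of a block of level $l-1$ with the number of its class, together with its digit $x_l$ if it belongs to a block of level $l$. Give the remaining rows one further label, and treat the columns in the same way. The pairs of labels partition $X\times Y$ into $O(b^4)$ rectangles. We define matrices $P_l$ and $R_l$ on each of them.
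\begin{itemize}
\item If both labels carry the same digit, let $P_l=0$ and $R_l=M_{l-1}-M_l$.
\item Otherwise the rectangle meets each block of level $l-1$ in at most one tile, which is not contained in a child. On this tile, $M-\lambda_lu_lv_l$ is a sum of $12$ nonnegative matrices of rank at most one. Each is at most $M\le u_{l-1}v_{l-1}$, so its factors can be scaled to make it $(l-1)$-bounded. Combine these factors over all blocks into a matrix $P_l$ of nonnegative rank at most $12$, and let $R_l=M_{l-1}-P_l-\lambda_lu_lv_l$.
\end{itemize}
In the second case, either $x_l\ne y_l$, or both $M_l$ and $u_lv_l$ vanish. So in both cases
\[
M_{l-1}-M_l=R_l+P_l+\lambda_lW_l-M_l\,[x_l\ne y_l].
\]
Summing over $l$ and using the definition of $\lambda_l$, we obtain
\begin{equation}\label{decomp}
M=\sum_{l=1}^T\Big(R_l+C_1\lambda_l\sum_{i<l}W_i\Big)+\sum_{l=1}^TP_l+\sum_{l=1}^T(4u_lv_l-M_l)\,[x_l\ne y_l].
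\end{equation}
On each of the $O(b^4)$ rectangles, $R_l$ vanishes on the blocks of level $l-1$. Moreover, by (R3), $R_l/(C_0\lambda_l)$ is a sum of $17$ matrices that are $(l-1)$-bounded. By Lemma~\ref{absorb}, the first sum in \eqref{decomp} has cost $O_T(b^5)$. The second has nonnegative rank $O(Tb^4)$. By \eqref{pm}, the third has nonnegative rank at most $8Tb$.
\end{proof}

\section{Upper Bounds for the Two Ranks}\label{upper}

In this section, we construct towers. The closest earlier results are the following.
\begin{enumerate}
\item Shitov \cite{S1} and Padrol and Pfeifle \cite{PP} showed that $n$-gons have linear extended formulations of size $\lceil6n/7\rceil$. Shitov \cite{S2} later obtained $O(n^{2/3})$. Gouveia, Robinson and Thomas \cite{GRT} gave semidefinite formulations of size $4\lceil n/6\rceil$.
\item Kwan, Sauermann and Zhao \cite{KSZ} obtained linear formulations of size $O(\sqrt n)$ for polygons inscribed in a circle and for random polytopes of fixed dimension. They factorize well-separated patches simultaneously and absorb the errors in the large slacks between patches. Our towers develop this idea over several levels.
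\item Black, Hertrich, Kober and Loho \cite{BHKL} showed that for every $n$-gon $P$ there is a polygon $Q$ such that $Q$ and $P+Q$ have linear formulations of size $O(\sqrt n)$.
\end{enumerate}

\subsection{Rank-Three Matrices}

Let $\Gamma$ be a continuous plane curve along which both coordinates, denoted $t$ and $a$, are strictly increasing. For $p,q\in\Gamma$, put
\[
D(p,q)=\int_p^q(a-a_p)\,dt\ \ge0.
\]
If $F$ is a convex function of $t$ with derivative $a$, then $D(p,q)$ is the height of the point $(t_q,F(t_q))$ above the tangent at $t_p$. In particular, $D$ has rank at most three. For all $p,q,r$,
\begin{align}
D(p,q)&=D(p,r)+(a_r-a_p)(t_q-t_r)+D(r,q),\label{three}\\
D(p,q)+D(q,p)&=(a_q-a_p)(t_q-t_p).\label{area}
\end{align}
The middle term of \eqref{three} is nonnegative if $r$ lies between $p$ and $q$, and nonpositive otherwise. All our estimates of $D$ come from these two identities. Reversing the curve by $(t,a)\mapsto(-t,-a)$ preserves $D$, and exchanging $t$ and $a$ transposes it.

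\subsubsection{Separated Families}

\begin{definition}
Let $\mathcal F$ be a family of disjoint sets, and let $E\ge0$ be a function of pairs of points in their union. The family is \emph{$K$-separated} for $E$ if there are positive functions $u,v$ such that
\begin{align*}
E(p,q)&\le Ku(p)v(q)&&\text{for $p,q$ in the same set},\\
E(p,q)&\ge u(p)v(q)&&\text{for $p,q$ in different sets}.
\end{align*}
It is \emph{$K$-good} if it can be partitioned into at most $K$ families that are $K$-separated.
\end{definition}

Fix $s\ge2$. All families below have at most $s$ members, and \emph{good} means $(2\log s)^{O(1)}$-good with an absolute implied constant. An \emph{arc} is a compact connected subset of $\Gamma$ with more than one point. We will prove that every family of disjoint arcs is good for $D$, however different their sizes are.

We say that $E$ \emph{models} $D$ if, for some $L=(2\log s)^{O(1)}$, we have $D\le LE$ within each arc and $E\le LD$ between different arcs. In that case a family that is good for $E$ is good for $D$: divide $u$ by $L$.

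\begin{lemma}\label{compose}
Partition a family $\mathcal F$ into groups. If the unions of the groups form a $K$-good family, and each group is $K'$-good, then $\mathcal F$ is $2KK'$-good.
\end{lemma}
\begin{proof}
After splitting into at most $KK'$ parts, we may assume that the unions are $K$-separated with weights $U,V$, and that each group is $K'$-separated with weights $u,v$. From each group, remove a set on which the supremum of $u/U$ is largest, and call this supremum $c$. The removed sets form a $K$-separated family.

For $p$ in the removed set and $q$ in another set of the group, $u(p)v(q)\le E(p,q)\le KU(p)V(q)$. Hence $c$ is finite if any set remains, and on the remaining sets $u/c\le U$ and $cv/K\le V$. With the weights $u/c$ and $cv/K$, the remaining sets of all groups form a $KK'$-separated family.
\end{proof}

We will twice use the following \emph{pairing procedure} on an ordered family whose members have been assigned numbers. Form disjoint pairs of consecutive members, and remove from each pair a member with the smaller number. The other member is its \emph{partner}. The removed members whose partner comes later form a \emph{forward class}, and the others form a \emph{backward class}. Repeat until one member is left. This produces $O(\log s)$ classes and a singleton. In a forward class, each partner lies before the next member of the class. In a backward class, it lies after the previous member.

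\begin{lemma}\label{flat}
Let $E(p,q)=w(p)\big(\xi(p)+\eta(q)\big)$ with $w>0$. Suppose that on each set $\sigma\in\mathcal F$, both $\xi$ and $\eta$ take values in a compact interval $I_\sigma\subset(0,\infty)$. If $\mathcal F$ can be ordered so that $\max I_\sigma\le\min I_\tau$ whenever $\sigma$ precedes $\tau$, then $\mathcal F$ is good for $E$.
\end{lemma}
\begin{proof}
Apply the pairing procedure to the numbers $\max I_\sigma/\min I_\sigma$.

In a forward class, let $c_\sigma=\min I_\sigma$. Then $\max I_\sigma\le\sqrt{c_\sigma c_\tau}$ when $\sigma$ precedes $\tau$. On $\sigma$, take $u=w\xi/\sqrt{c_\sigma}$ and $v=\eta/\sqrt{c_\sigma}$.

In a backward class, or for a singleton, let $c_\sigma=\max I_\sigma$. Then $\sqrt{c_\sigma c_\tau}\le\min I_\tau$ when $\sigma$ precedes $\tau$. On $\sigma$, take $u=w\sqrt{c_\sigma}$ and $v=\sqrt{c_\sigma}$.

In both cases, $u(p)v(q)$ is at least $w(p)\max(\xi(p),\eta(q))$ within a set, and at most this quantity between different sets. So each class is $2$-separated.
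\end{proof}

Let $\mu$ be one of the coordinates $t,a$. Write $\mu(\sigma)$ for its variation along an arc $\sigma$, and put $m=\lceil\log s\rceil+1$. A family of arcs is \emph{$\mu$-padded} if each arc $\sigma$ is at $\mu$-distance at least $\mu(\sigma)/(4m)$ from all the others. It is a \emph{$\mu$-chain} if some function $g=\pm\mu+\text{const}$ is positive on the arcs, and any two values of $g$ on different arcs differ by a factor of at least $4$. The chain is increasing or decreasing according to the sign. Subtracting a positive constant from $g$ preserves the factor $4$ wherever $g$ stays positive. The \emph{hull} of a group of arcs is the smallest arc containing them.

\begin{lemma}\label{twolevel}
A family of disjoint arcs can be partitioned into $O(\log s)$ classes, each of which is a union of $\mu$-chains whose hulls are disjoint and form a $\mu$-padded family.
\end{lemma}
\begin{proof}
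Let $[c_i,d_i]$ be the range of $\mu$ on the $i$th arc, and put $\tau_i=(d_i-c_i)/(3m)$. Let $j(i)$ be the least $j\ge0$ such that
\begin{equation}\label{reach}
c_i-c_{i-2^j}\ge(j+1)\tau_i
\quad\text{and}\quad
d_{i+2^j}-d_i\ge(j+1)\tau_i.
\end{equation}
An inequality with an index out of range is considered true, so $j(i)<m$. The arcs with $j(i)=0$ form two padded families according to the parity of $i$, and each arc is a chain by itself.

Now fix $j\ge1$. If $j(i)=j$, one of the inequalities \eqref{reach} fails for $j-1$. By symmetry, it is enough to treat the indices for which the first one fails. Group them by the value of $\lfloor i/2^{j-1}\rfloor$, and form three classes according to this value modulo $3$. If $f$ is the first index of a group, every index $i$ of the group satisfies
\begin{equation}\label{close}
c_i-c_f<j\tau_i<(d_i-c_i)/3.
\end{equation}

Let $i$ be the last index of the group. Its hull has $\mu$-length at most $4m\tau_i$. Indices in other groups of the class differ from $i$ by more than $2^j$. By \eqref{reach} and \eqref{close}, their arcs are at $\mu$-distance at least $\tau_i$ from this hull. So the hulls are padded.

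Finally, let $g=\mu-c$ with $c$ slightly smaller than $c_f$. By \eqref{close}, $g$ grows by a factor greater than $4$ along each arc of the group. Taking every second arc therefore gives a chain. This splits each class in two, and the hulls remain padded.
\end{proof}

\begin{lemma}\label{padded}
An $a$-padded or $t$-padded family is good for $D$.
\end{lemma}
\begin{proof}
By symmetry, assume that the family is $a$-padded. Apply Lemma~\ref{twolevel} with $\mu=t$ and fix a class. For $p$ in an arc $\sigma$, let $A(p)=a(\sigma)$, and let $H(p)$ be the $t$-length of the hull of the chain containing $\sigma$. Splitting the class into four parts, we retain every second chain, and every second arc of each retained chain. We define a model $E$ on the retained arcs.

For $p,q$ in different chains, let $E(p,q)=A(p)H(q)$. Taking $r$ in an omitted chain between them in \eqref{three} gives $D(p,q)\ge E(p,q)/(4m)^2$.

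Now consider one chain, which we may assume to be increasing. Choose its function $g$ so that $g\le2H$. For a retained arc $\sigma$, let $p_\sigma$ be its first point. Let $r_\sigma$ be a point of the omitted arc just before it in the chain, with $r_\sigma=p_\sigma$ if there is none. For $p\in\sigma$ and $q$ in this chain, put
\[
\xi(p)=g(r_\sigma)+\frac{D(p,p_\sigma)}{A(p)},
\qquad
E(p,q)=A(p)\big(\xi(p)+g(q)\big).
\]
By \eqref{area}, $g(r_\sigma)\le\xi(p)\le g(p)$. Hence Lemma~\ref{flat} applies with $I_\sigma=[g(r_\sigma),\max_\sigma g]$, and the retained arcs of the chain are good for $E$. Also $E(p,q)\le4A(p)H(q)$ within a chain. By Lemma~\ref{compose}, the whole retained family is good for $E$.

It remains to compare $E$ and $D$ within a chain. Let $p\in\sigma$.
\begin{itemize}
\item If $q\in\sigma$, then $D(p,q)\le D(p,p_\sigma)+D(p_\sigma,q)\le E(p,q)$.
\item If $q$ lies in a later arc, then $E(p,q)\le2A(p)g(q)$. A point $r$ in an omitted arc between them gives $D(p,q)\ge\frac{A(p)}{4m}\cdot\frac34g(q)$.
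\item If $q$ lies in an earlier arc, then $E(p,q)\le2A(p)\xi(p)$. We have $D(p,q)\ge D(p,p_\sigma)$, and $r=r_\sigma$ gives $D(p,q)\ge\frac{A(p)}{4m}\cdot\frac34g(r_\sigma)$.
\end{itemize}
Thus $E$ models $D$.
\end{proof}

\begin{lemma}\label{chains}
A family that is both an $a$-chain and a $t$-chain is good for $D$.
\end{lemma}
\begin{proof}
Let $h$ and $g$ be the functions of the $a$-chain and the $t$-chain. After reversing the curve, we may assume that $h$ increases. A single arc is $1$-separated, so we can set the first and last arcs aside. Splitting the rest in two, we retain every second arc. Each retained arc now has an omitted arc on either side.

\emph{Case 1: $g$ increases.} Let $o$ be the first point of the first arc of the original family. Shift $h$ and $g$ so that they vanish at $o$. Put $\xi(p)=D(p,o)$, $\eta(q)=D(o,q)$ and $E(p,q)=\xi(p)+\eta(q)$. By \eqref{three},
\[
D(p,q)=E(p,q)-h(p)g(q)\le E(p,q).
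\]
Let $p,q$ lie in different retained arcs, and take $r$ in an omitted arc between them. In either order, $D(p,q)\ge|a_r-a_p|\,|t_q-t_r|\ge\frac94h(p)g(q)$. Hence $E(p,q)\le2D(p,q)$, and $E$ models $D$. If $p$ comes first, then also
\[
\max(\xi(p),\eta(p))\le h(p)g(p)\le3h(r)g(r)\le\min(\xi(q),\eta(q)).
\]
So Lemma~\ref{flat} applies.

\emph{Case 2: $g$ decreases.} Let $p_\sigma,q_\sigma$ be the first and last points of $\sigma$. Apply the pairing procedure to the retained arcs with the numbers $D(p_\sigma,q_\sigma)$. The map $(t,a)\mapsto(-a,-t)$ preserves these numbers and the assumptions of this case. It transposes $D$ and exchanges forward and backward classes. We therefore need only treat a backward class.

For an arc $\sigma$ of this class, let $r_\sigma$ be a point of the omitted arc just after it. For $p\in\sigma$, put
\[
\xi(p)=g(r_\sigma)+\frac{D(p,q_\sigma)}{h(p)},
\qquad
E(p,q)=h(p)\big(\xi(p)+g(q)\big).
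\]
The partner $\sigma'$ of $\sigma$ comes before $\sigma$, so
\[
D(p,q_\sigma)\le D(p_\sigma,q_\sigma)\le D(p_{\sigma'},q_{\sigma'})\le h(p)g(p_{\sigma'}).
\]
On $\sigma$, both $\xi$ and $g$ thus take values in $I_\sigma=[g(r_\sigma),2g(p_{\sigma'})]$. If $\tau$ is an earlier member of the class, then $r_\tau$ lies before $\sigma'$, and $\min I_\tau\ge4g(p_{\sigma'})>\max I_\sigma$. By Lemma~\ref{flat}, the class is good for $E$. To see that $E$ models $D$, let $p\in\sigma$.
\begin{itemize}
\item If $q\in\sigma$, then $D(p,q)\le D(p,q_\sigma)$ when $q$ comes after $p$, and $D(p,q)\le h(p)g(q)$ otherwise. So $D(p,q)\le E(p,q)$.
\item If $q$ lies in an earlier arc, then $E(p,q)\le2h(p)g(q)$. An omitted arc between them gives $D(p,q)\ge\frac9{16}h(p)g(q)$.
\item If $q$ lies in a later arc, then $E(p,q)\le2h(p)\xi(p)$. We have $D(p,q)\ge D(p,q_\sigma)$, and $r=r_\sigma$ gives $D(p,q)\ge\frac94h(p)g(r_\sigma)$. \qedhere
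\end{itemize}
\end{proof}

\begin{corollary}\label{allgood}
Every family of at most $s$ disjoint arcs is $(2\log s)^{O(1)}$-good for $D$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{twolevel} with $\mu=a$. The hulls are good by Lemma~\ref{padded}, so Lemma~\ref{compose} reduces the claim to $a$-chains. The same argument with $\mu=t$ reduces it to Lemma~\ref{chains}.
\end{proof}

\subsubsection{The Semidefinite Rank}

\begin{theorem}\label{rank3}
For every $\varepsilon>0$, every nonnegative matrix $M$ of rank at most three with $n$ columns satisfies $\psd(M)=O_\varepsilon(n^{1/4+\varepsilon})$.
\end{theorem}
\begin{proof}
\emph{Reduction to $D$.} Delete the zero columns and scale the others to sum to one, as in \cite{GG}. Their convex hull $P$ has at most $n$ vertices, and we may assume that it is two-dimensional. Each row is an affine function that is nonnegative on $P$, hence a nonnegative combination of the slacks of its edges. So it suffices to treat the slack matrix of $P$.

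Choose coordinates in which no edge is vertical. By symmetry, consider only the lower edges, which form the graph of a convex function $F$. The slack of a vertex $(t,z)$ with respect to such an edge $\ell$ is
\[
\big(z-F(t)\big)+\big(F(t)-\ell(t)\big).
\]
The first term has nonnegative rank at most one. The second is a submatrix of $D$ on at most $2n$ points of the graph of the subdifferential of $F$. The map $(t,a)\mapsto(t+\delta a,a+\delta t)$ makes both coordinates strictly increasing, and $D$ converges as $\delta\to0^+$. By closedness, it suffices to bound the semidefinite rank of $D$ on $2n$ points of a curve $\Gamma$ as above.

\emph{The tower.} Fix $T$, let $s=\lceil(2n)^{1/T}\rceil$, and add points until there are $s^T=O_T(n)$. For $0\le l\le T$, choose $s^l$ disjoint arcs of level $l$, each containing $s^{T-l}$ consecutive points, with the levels nested. Apply Corollary~\ref{allgood} to the $s$ subarcs of each arc of level less than $T$. This colors the arcs with $K=(2\log s)^{O(1)}$ colors, so that siblings of the same color are $K$-separated.

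Partition the columns into at most $K^T$ parts according to the colors of the arcs containing them. In one part, the blocks of level $l$ correspond to the arcs of level $l$ that contain a column. The rows of such a block are all the given points in its arc. Its weights are those of the separated family. Then (T1) holds, since $D(p,p)=0$.

As classes we take the $s$ subarcs. To obtain (T2), we decrease the column weights. Let $\ell_p(z)$ be the height of $z\in\R^2$ above the tangent at $t_p$, and put $z_q=(t_q,F(t_q))$, so that $D(p,q)=\ell_p(z_q)$. On each arc $\sigma$ that gives a block, replace $v$ by
\[
v(q)=\sup_{p\in\sigma}\frac{\ell_p(z_q)}{Ku(p)}.
\]
This is positive and at most the old weight, and both separation inequalities remain true.

Let $q_1,q_2$ be the endpoints of $\sigma$, and let $z_0$ be the intersection of the tangents there. By convexity, $\ell_p(z_0)\le0$ for $p\in\sigma$ and $\ell_p(z_0)\ge0$ for $p\notin\sigma$. For $q\in\sigma$, write $z_q$ as a convex combination $\alpha_0z_0+\alpha_1z_{q_1}+\alpha_2z_{q_2}$, with coefficients depending on $q$. Then $v(q)\le\alpha_1v(q_1)+\alpha_2v(q_2)$. For $p$ in a sibling arc, with $u(p)=0$ if that arc gives no block, we have
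\begin{align*}
D(p,q)-u(p)v(q)={}&\alpha_0\,\ell_p(z_0)+\sum_{i=1}^2\alpha_i\big(D(p,q_i)-u(p)v(q_i)\big)\\
&+u(p)\big(\alpha_1v(q_1)+\alpha_2v(q_2)-v(q)\big).
\end{align*}
This is a nonnegative factorization with four terms, which proves (T2).

Theorem~\ref{main} now gives $\psd(M)=O_T\big((2\log s)^{O(T)}s^6n^{1/4}\big)$. Take $T>6/\varepsilon$.
\end{proof}

\begin{remark}\label{lp3}
The same proof gives $\rank_+(M)=O_\varepsilon(n^{1/2+\varepsilon})$.
\end{remark}

\subsection{Rank-Four Matrices}

In dimension three, there is no order along the boundary. We build the levels from the sizes of the entries instead.

A \emph{scheme} is a rooted tree whose inner nodes are marked ``rows'' or ``columns''. It is realized on a matrix by partitioning, at each node, the current rows or columns among the children of that node. Empty parts are allowed. The leaves then partition the matrix into rectangles. Realizations of one scheme on all blocks of a system combine into a realization on the whole matrix, with the rows and columns outside the blocks assigned arbitrarily.

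We use the $\varepsilon$-net theorem \cite{HW}: for $s\ge2$, every finite $Y\subset\R^3$ has a subset of size $O(s\log s)$ meeting each open halfspace that contains more than $|Y|/s$ points of $Y$. Steps 2 and 3 below follow the construction of shallow cuttings \cite{M92}.

\begin{lemma}\label{blocks}
For every $\eta>0$ there is $K\ge1$ with the following property. For all $n$ and $0<\theta\le1$, there is a scheme with $O_\eta((n/\theta)^\eta)$ leaves that can be realized on every normalized matrix with at most $n$ columns so that each leaf has a system of blocks, with entries at most $K\theta$ inside the blocks and at least $\theta$ outside.
\end{lemma}
\begin{proof}
Let $s$ be a large integer depending on $\eta$, let $h=\lceil s^{\eta/6}\rceil$, and let $K>5$. Let $\Phi(M)\ge1$ be the largest absolute value of a minor of $M/\theta$, including the empty minor. We construct a scheme $S(N,d)$ for all normalized matrices with at most $N$ columns and $\Phi\le(K/5)^d$. Its shape will depend only on $N$ and $d$. Let $f(N,d)$ be its number of leaves.

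If $d=0$, the whole matrix is one block. If $N\le s$, split it into single columns, and let the entries below $\theta$ form the block. Otherwise proceed as follows.
\begin{enumerate}
\item Split off the columns whose entries are all at most $K\theta$. They form one block. Let $Y$ be the set of the other columns.

\item Choose a net $R\subseteq Y$ as above, and add to it an affine basis of $Y$. Then $|R|\le\rho$ for a fixed $\rho=O(s\log s)$. For each $y_0\in R$ in turn, split off the rows $x$ with $M(x,y_0)\le\theta$.

Let $\Phi'$ be the value of $\Phi$ on such a part. Take a submatrix attaining $\Phi'$; it has order at most four. Border it with the column $y_0$ and with a row whose entry in $y_0$ exceeds $K\theta$. The bordered determinant is at most $\Phi$ in absolute value, and it is zero if $y_0$ is repeated. Expansion along $y_0$ gives $K\Phi'\le\Phi+4\Phi$. So we can use $S(N,d-1)$ on each of these parts.

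\item For each remaining row $x$, the affine function $M(x,\cdot)-\theta$ is positive on $R$. The affine functions on the affine hull of $Y$ that are nonnegative on $R$ form a cone over a polytope of dimension at most three with at most $\rho$ facets. By Euler's formula, this cone has a triangulation into $O(\rho)$ simplicial cones. Assign $x$ to a cone $\tau$ containing $M(x,\cdot)-\theta$.

Let $Y_\tau$ be the set of points of $Y$ at which some generator of $\tau$ is negative. The net property gives $|Y_\tau|\le4N/s$. If $x$ is assigned to $\tau$ and $y\notin Y_\tau$, then $M(x,y)\ge\theta$.

\item Color the cones independently at random with $h^3$ colors. Call a column \emph{bad} if it lies in two sets $Y_\tau$ of the same color. Only $O(N\log s/h)$ columns lie in more than $h$ sets. Any other column is bad with probability at most $1/h$. For large $s$, we can thus fix a coloring with at most $N/\sqrt h$ bad columns. Split them off and use $S(N/\sqrt h,d)$ on them.

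\item On the other columns, split the rows by color. For each color, the rows assigned to $\tau$ and the columns in $Y_\tau$ define a system of blocks, and all entries outside these blocks are at least $\theta$. Realize $S(4N/s,d)$ on all these blocks at once.
\end{enumerate}
For $N>s$ and $d\ge1$, we obtain
\[
f(N,d)\le1+\rho f(N,d-1)+f(N/\sqrt h,d)+h^3f(4N/s,d).
\]
Choose $s$ so large that $h\le s$, $h^{-\eta/2}\le1/4$ and $h^3(4/s)^\eta\le1/4$; we may assume $\eta\le1$. Induction gives $f(N,d)\le s(4\rho)^dN^\eta$ for $N\ge1$. Initially $\Phi\le24\theta^{-4}$, so we can take $d=\lceil\log(24\theta^{-4})/\log(K/5)\rceil$. If $K$ is large enough, then $(4\rho)^d=O_\eta(\theta^{-\eta})$.
\end{proof}

\begin{theorem}\label{rank4}
Let $M$ be a nonnegative matrix of rank at most four with $n$ columns, whose nonzero entries lie in $[1,\kappa]$. For every $\varepsilon>0$,
\[
\rank_+(M)=O_\varepsilon(\kappa^\varepsilon n^{1/2+\varepsilon})
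\quad\text{and}\quad
\psd(M)=O_\varepsilon(\kappa^\varepsilon n^{1/4+\varepsilon}).
\]
\end{theorem}
\begin{proof}
Delete the zero columns and normalize $M$. By \eqref{nu}, its nonzero entries lie in $[1/(4\kappa),1]$. Let $T=\lceil100/\varepsilon\rceil$ and $\eta=\varepsilon/(4T)$, and take $K$ from Lemma~\ref{blocks}. Put $r=(8\kappa K)^{1/T}$ and $\theta_l=r^{-l}$.

For $l=1,\dots,T$, apply Lemma~\ref{blocks} with $\theta=\theta_l$ to all blocks of level $l-1$ at once. This partitions $M$ into $O_\varepsilon((n\kappa)^{\varepsilon/4})$ rectangles with nested systems of blocks. Fix one of them. Entries in a block of level $l$ are at most $K\theta_l$, so the blocks of level $T$ are zero. In a block of level $l-1$, the entries outside the children are at least $\theta_l$.

Delete each block of level $l\ge1$ whose entries all exceed $\theta_l/2$, together with its descendants. On the remaining blocks, set $u_l=\theta_l/4$ and $v_l=1$. Then (T1) holds with distortion $4K$.

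Consider a remaining block of level $l-1$. By Lemma~\ref{basis}(c), its rows and columns can be given $O((Kr)^4)$ labels so that entries with the same pair of labels differ by at most $\theta_l/20$. Choose in each child an entry that is at most $\theta_l/2$. The columns of these entries have distinct labels, since entries between two children are at least $\theta_l$. So there are $O((Kr)^4)$ children. Refining the labels by the children gives at most $b=O((Kr)^8)$ classes.

On a tile not contained in a child, $M=cJ+E$ with $c\ge\theta_l/2$, $|E|\le\theta_l/20$ and $\rank(E)\le5$. Also $u_lv_l$ is a constant, at most $\theta_l/4$. By Lemma~\ref{basis}(b), $(\theta_l/4)J+E$ has nonnegative rank at most $10$, which gives (T2).

Finally $b^6=O_\varepsilon(\kappa^{48/T})$, and the result follows from Theorem~\ref{main}.
\end{proof}

\section{Applications}\label{appl}

\subsection{Slack Matrices}

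A polygon is \emph{generic} if the coordinates of its vertices are algebraically independent over the rationals, as they are for almost all polygons. A generic $n$-gon requires linear formulations of size at least $\sqrt{2n}$ \cite{FRT} and semidefinite formulations of size at least $(2n)^{1/4}$ \cite{GRT}. Theorem~\ref{rank3} therefore gives the following.

\begin{corollary}
Every convex $n$-gon has a semidefinite extended formulation of size at most $n^{1/4+o(1)}$. For every generic $n$-gon, the smallest size is $n^{1/4+o(1)}$, whereas every linear extended formulation has size at least $\sqrt{2n}$.
\end{corollary}

\begin{corollary}\label{lattice}
A polytope with $n$ vertices in $\{0,\dots,N\}^3$ has a linear extended formulation of size $O_\varepsilon(N^\varepsilon n^{1/2})$ and a semidefinite one of size $O_\varepsilon(N^\varepsilon n^{1/4})$.
\end{corollary}
\begin{proof}
Writing the facet inequalities as determinants gives an integer slack matrix of rank at most four with entries $O(N^3)$. Apply Theorem~\ref{rank4} with a smaller $\varepsilon$, and use $n\le(N+1)^3$.
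\end{proof}

Neither exponent can be lowered. There are $n$-gons with integer vertices in $[0,2n]\times[0,4n^2]$ that require linear size $\Omega((n/\log n)^{1/2})$ \cite{FRT}, and others that require semidefinite size $\Omega((n/\log n)^{1/4})$ \cite{BDP}. The same bounds hold for pyramids over them.

\subsection{Approximation of Convex Bodies}

A convex body in the unit cube of $\R^d$ is within Hausdorff distance $\delta$ of a polytope with $O(\delta^{-(d-1)/2})$ vertices, and a ball needs that many \cite{BI,D74}. Semidefinite formulations essentially reduce this number to its fourth root in the plane and in space.

\begin{corollary}
Let $d\in\{2,3\}$ and $0<\delta<1$. Every convex body in $[0,1]^d$ is within Hausdorff distance $\delta$ of a polytope that has a linear extended formulation of size $O_\varepsilon(\delta^{-(d-1)/4-\varepsilon})$ and a semidefinite one of size $O_\varepsilon(\delta^{-(d-1)/8-\varepsilon})$.
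\end{corollary}
\begin{proof}
Take an approximation within $\delta/2$ that has $O(\delta^{-(d-1)/2})$ vertices. Round them to a grid of mesh $\delta/4$, and apply Corollary~\ref{lattice} with $N=O(1/\delta)$.
\end{proof}

\subsection{Euclidean Distance Matrices}

The matrix of squared distances between $n$ points on a line, studied in \cite{GG}, has rank at most three. For points in the plane it has rank at most four. Theorem~\ref{rank4} shows that its nonnegative rank is $O_\varepsilon(N^\varepsilon\sqrt n)$ for any $n$ distinct points of $\{0,\dots,N\}^2$.

\section{Concluding Remarks}

We have shown that the counting lower bounds give the right exponents for all matrices of rank three, and for matrices of rank four with polynomially bounded integer entries. Table~\ref{summary} collects the results.

\begin{table}[ht!]
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$n$ columns & $\rank_+$ & $\psd$\\
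\hline
rank $3$ & $n^{1/2+o(1)}$ (Remark~\ref{lp3}) & $n^{1/4+o(1)}$ (Theorem~\ref{rank3})\\
rank $4$, integer entries $n^{O(1)}$ & $n^{1/2+o(1)}$ (Theorem~\ref{rank4}) & $n^{1/4+o(1)}$ (Theorem~\ref{rank4})\\
rank $4$, arbitrary entries & $n^{1/2+o(1)}$? & $n^{1/4+o(1)}$?\\
\hline
\end{tabular}
\caption{Worst-case nonnegative and semidefinite ranks. The lower bounds are from \cite{BDP,FRT,GRT}.}
\label{summary}
\end{center}
\end{table}

We do not know whether the factor $n^\varepsilon$ in Theorem~\ref{rank3} can be removed. Our method stops at rank four, because both the exponent in Lemma~\ref{packing} and the linear size of the triangulation in Lemma~\ref{blocks} rely on dimension at most three. In rank four we also needed a bound on the entries, which we expect to be unnecessary.

\begin{conjecture}
The bounds of Theorem~\ref{rank4} hold without the factor $\kappa^\varepsilon$.
\end{conjecture}

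\end{document}
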